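\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Every $p$-adic rational map is regular or stochastic\\ when $p$ is large compared with its degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a rational map of degree $d\geq 2$ over $\Qp$. We prove that if $p$ is large in terms of $d$ alone, then Haar almost every orbit converges to an attracting cycle, or falls into an open minimal set, or is equidistributed with respect to one of at most $2d-2$ absolutely continuous invariant measures on the Julia set. Nothing is assumed about the critical orbits. The boundary of the Julia set has dimension less than one, and the Julia set of a polynomial has measure zero.

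The results on the Julia set extend to finite extensions of $\Qp$. The invariant measures exist as soon as the critical points in the Julia set are tame and the residue field has more than $3^E$ elements, where $E$ is the product of their local degrees. Fibonacci maps show that an exponential bound in $E$, and a doubly exponential bound in $d$, are necessary. For every $p>d$, we prove that Haar measure has at most $2d-2$ ergodic components on the Julia set.
\end{abstract}

\noindent{\bf Mathematics Subject Classification (2020):} 37P20, 37P40, 37C40, 37A25

\vspace{1.5ex}\noindent{\bf Key words:} $p$-adic dynamics, Julia set, Haar measure, ergodicity, invariant measure, recurrent critical point

\section{Introduction}

A rational map $f$ over a finite extension $K$ of $\Qp$ acts on the compact space $\PP(K)$, which carries a natural Haar measure. The basic problem of $p$-adic ergodic theory is to describe the distribution of almost every orbit.

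On the Fatou set the answer is well understood. Lindahl \cite{Lindahl} estimated the linearization disc of an indifferent fixed point and determined when the spheres inside it are ergodic; see also Anashin \cite{Anashin}. Fan and Liao \cite{FL} decomposed polynomials over $\Zp$ into minimal subsystems. These local descriptions become global through Rivera-Letelier's classification of the Fatou set \cite{RL} and Benedetto's no wandering domains theorem \cite{Ben}.

Less is known on the Julia set. Expanding repellers are subshifts of finite type \cite{FLWZ}, and the $C^1$ maps preserving Haar measure were classified by Kingsbery, Levin, Preygel and Silva \cite{KLPS}. The Julia set may be all of $\PP(K)$ \cite{FFMW}, so it cannot be neglected. The closest work to ours is that of Fan, Liao, Nie and Wang \cite{FLNW1,FLNW2}. They obtain a countable Markov coding and statistical laws when all critical points in the Julia set are preperiodic.

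The difficulty lies in recurrent critical points. In real dynamics these produce quadratic maps whose typical orbits have no asymptotic distribution \cite{HK}, and polynomials with wild attractors \cite{BKNS}. In complex dynamics there are quadratic Julia sets of positive area \cite{BC}. Accordingly, Palis' conjecture \cite{Palis} and Lyubich's regular or stochastic theorem \cite{Lyu} concern only typical maps. Results for individual maps require hypotheses such as growth of the derivative along the critical orbits \cite{BRSS,RS}.

This paper has three aims. First, we show that when the residue field is large, the regular or stochastic description holds for \emph{every} tame $p$-adic map, with no exceptional parameters. Second, we determine the order of magnitude of the residue field size required for this. Third, with no condition on that size, we bound the number of ergodic components, in analogy with theorems of Blokh and Lyubich \cite{BL} and of van Strien and Vargas \cite{SV} on interval maps.

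The main new ingredient is Lemma \ref{lip}. It says that shrinking a ball by one level changes the closest approach of its whole forward orbit to the critical points by a bounded number of levels. The bound depends only on the local degrees. We apply it to a Markov chain of balls, which is a variant of Hofbauer's tower \cite{Hof}. Studying the drift of a random walk on the scales around a critical point is an idea from real dynamics \cite{BKNS}, and Lemma \ref{decay} is a version of the standard drift criterion for Markov chains \cite{MT}.

\section{Summary of results}

Throughout, $K$ is a finite extension of $\Qp$ with ring of integers $\cO$, uniformizer $\pi$ and a residue field of $q$ elements. We normalize $|\pi|=1/q$. We give $X=\PP(K)$ the spherical metric, in which it has dimension one, and the $\mathrm{PGL}_2(\cO)$-invariant probability measure $m$. The terms `almost every' and `absolutely continuous' refer to $m$.

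Let $f\in K(x)$ have degree $d\geq2$. We write $J$ for the intersection of $X$ with the Julia set of $f$ in $\PP(\Cp)$, and $\partial J$ for its boundary in $X$. Let $e(c)$ be the local degree of $f$ at $c$. We call $f$ \emph{tame} if $p\nmid e(c)$ for all $c\in J$, which is automatic when $p>d$. Put
\[
E=\prod_{c\in J}e(c).
\]
Since $e\leq 2^{e-1}$, we have $E\leq 4^{d-1}$. A point $x$ is \emph{generic} for a measure $\nu$ if the averages of the point masses at $x,f(x),\dots,f^{n-1}(x)$ converge weakly to $\nu$.

\begin{thmA}[Invariant measures on the Julia set]\label{A}
Suppose that $f$ is tame and $q>3^E$. Then the following statements hold.
\begin{enumerate}
\item The upper box dimension of $\partial J$ is less than one. In particular, $J$ has measure zero or non-empty interior.
\item There are finitely many ergodic, absolutely continuous invariant probability measures on $J$ such that almost every point of $J$ is generic for one of them.
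\item Each of these measures has the form $\frac1\ell\sum_{j<\ell}f^j_*\nu'$, where $\nu'$ is invariant and mixing for $f^\ell$. If $s>1$ and $q>3^{sE}$, then the correlations of H\"older functions under $(f^\ell,\nu')$ are $O(n^{1-s})$. If $q>9^E$, then H\"older functions satisfy the central limit theorem.
\end{enumerate}
\end{thmA}

Together with the dynamics on the Fatou set, this describes almost every orbit in $\PP(\Qp)$.

\begin{thmA}[Regular or stochastic dynamics over $\Qp$]\label{B}
Let $p>3^{4^{d-1}}$ and let $f\in\Qp(x)$ be any map of degree $d$. Then almost every $x\in\PP(\Qp)$ has one of the following properties.
\begin{enumerate}
\item Its orbit converges to an attracting cycle.
\item Its orbit enters a compact open subset of the Fatou set on which $f$ is minimal and uniquely ergodic.
\item It is generic for one of at most $2d-2$ ergodic, absolutely continuous invariant probability measures on $J$.
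\end{enumerate}
\end{thmA}

For polynomials the third alternative disappears when $p$ is large enough.

\begin{thmA}[Julia sets of polynomials]\label{C}
Suppose that $p>d$ and $q>3^{(d-1)!\,2^{d-1}}$. Then, for every polynomial of degree $d$ over $K$, the set $J$ has upper box dimension less than one, and hence measure zero.
\end{thmA}

The size of the bounds in Theorems \ref{A} and \ref{B} is forced by examples. Let $\phi=(1+\sqrt5)/2$.

\begin{thmA}[Sharpness]\label{D}
Let $k\geq0$, and let $p>2k+3$ be a prime with $p\equiv3\pmod 4$. There is a tame map $f\in\Qp(x)$ of degree at most $4k+9$, with a recurrent critical point, such that $J=\Zp$ and $E=2^{k+1}$. If $p<\phi^{E/2}$, then $J$ carries no absolutely continuous invariant probability measure.
\end{thmA}

Thus $3^E$ cannot be replaced by a subexponential function of $E$. Moreover, Theorem \ref{B} holds up to a degree of order $\log\log p$, and for large $p\equiv 3\pmod 4$ it fails in a degree of the same order. For fixed $k$ and large $p$, the maps of Theorem \ref{D} realize the third alternative of Theorem \ref{B}.

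Our last result needs no condition on $q$.

\begin{thmA}[Ergodic components]\label{E}
If $f$ is tame, then up to a null set $J$ is a union of finitely many completely invariant sets on each of which $f$ is ergodic with respect to $m$. If $p>d$, there are at most $2d-2$ of them.
\end{thmA}

\section{Preliminaries}

We assume from now on that $f$ is tame. The set $J$ is compact, and a point $x\in X$ lies in $J$ if and only if $f(x)$ does. For the basic mapping properties of discs we refer to \cite{BenBook}. We also use Hsia's version of Montel's theorem \cite{Hsia}: a family of rational maps omitting two values on a disc of $\PP(\Cp)$ is equicontinuous there.

\subsection{The action on balls}

A \emph{ball of depth} $n\geq1$ is a closed ball $B\subset X$ of radius $q^{-n}$. It is the union of $q$ balls of depth $n+1$, called its \emph{children}. If $n\geq 2$, its \emph{parent} is denoted by $B^+$. A ball of depth $n+j$ inside $B$ is said to lie $j$ \emph{levels below} $B$. We write $\hat B$ for the closed disc of $\PP(\Cp)$ with the same center and radius as $B$.

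A \emph{similarity} is a bijection between two balls that multiplies all distances by a constant. It maps children onto children and preserves relative measure.

\begin{lemma}\label{local}
There is $n_0\geq 1$ such that the following holds for every ball $B$ contained in a ball of depth $n_0$ that meets $J$.
\begin{enumerate}
\item $B$ contains at most one critical point, and this point lies in $J$. We let $e(B)$ be its local degree, and put $e(B)=1$ if there is none.
\item There is a ball $F(B)$ with $f(\hat B)=\widehat{F(B)}$. If $e(B)=1$, then $f:B\to F(B)$ is a similarity.
\item If $B'$ is a child of $B$, then $F(B')$ lies $e(B')$ levels below $F(B)$.
\item Each child of $F(B)$ contains $F(B')$ for at most $e(B)$ children $B'$ of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c\in J$ and $e=e(c)$. Move $c$ and $f(c)$ to $0$ by elements of $\mathrm{PGL}_2(\cO)$. On a sufficiently small disc we have $|f|<1$ and $f(x)=bx^e(1+h(x))$ with $|h|<1$. Since $p\nmid e$, the series $y=x(1+h(x))^{1/e}$ is an isometric coordinate defined over $K$, and $f=by^e$.

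Hence the disc $|y|\leq r$ is mapped onto a disc of radius $|b|r^e$, and the induced map on children is $\xi\mapsto\xi^e$ up to a constant factor. If $|y'-y|<|y|$, then $|y'^e-y^e|=|y|^{e-1}|y'-y|$. This gives all four statements for the balls near $c$. Now cover $J$ by finitely many such neighborhoods.
\end{proof}

We call $B$ \emph{critical} if $e(B)>1$. In that case $f(B)$ may be a proper subset of $F(B)$.

\subsection{Large and small balls}

A \emph{$J$-ball} is a ball that meets $J$. If $B$ is a $J$-ball, then $F^t(B)$ is defined until its depth first falls below $n_0$. By Montel's theorem this happens after finitely many steps.

A $J$-ball is called \emph{large} if it contains a ball $F^t(B)$, where $t\geq 0$ and $B$ is a $J$-ball of depth exactly $n_0$. All other $J$-balls are called \emph{small}. There are finitely many large balls, and they include all $J$-balls of depth at most $n_0$. The \emph{escape time} of a $J$-ball is
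\[
T(B)=\min\{t\geq0: F^t(B)\text{ is large}\}.
\]
The definitions and Lemma \ref{local} give the following two properties.
\begin{enumerate}
\item[(P1)] $T$ is finite, and $B\subseteq B'$ implies $T(B')\leq T(B)$.
\item[(P2)] If $B$ is small, then $F(B)$ lies $e(B)$ levels below $F(B^+)$. If moreover $B^+$ is large, then so is $F(B^+)$.
\end{enumerate}
We fix $T_0\geq1$ such that $T(B)\leq T_0$ for every $J$-ball $B$ that is a child of a large ball.

\subsection{Induced maps}

We use the following special case of Young's results \cite[Theorems 1, 3 and 4]{Young}.

\begin{proposition}\label{young}
Let $g:X\to X$ be a rational map. Suppose that a ball $C$ is partitioned, up to a null set, into proper subballs $B_i$. Suppose that $g^{r_i}(B_i)=C$, and that $g^t$ is a similarity on $B_i$ for all $t\leq r_i$. Let $r$ be the function equal to $r_i$ on $B_i$, and assume that $r\in L^s(m)$ for some $s>1$. Then
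\begin{equation}\label{nu}
\nu=\Big(\int_C r\,dm\Big)^{-1}\sum_i\sum_{t<r_i}g^t_*(m|_{B_i})
\end{equation}
is an ergodic, absolutely continuous invariant probability measure. If $\gcd(r_i)=1$, then $\nu$ is mixing and
\[
\int(\psi_1\circ g^n)\psi_2\,d\nu-\int\psi_1\,d\nu\int\psi_2\,d\nu=O(n^{1-s})
\]
for bounded $\psi_1$ and H\"older $\psi_2$. If also $s>2$, then H\"older functions satisfy the central limit theorem, possibly with variance zero.
\end{proposition}

Indeed, the associated tower has no distortion. Each return to $C$ expands distances by a factor of at least $q$, so H\"older functions on $X$ lift to H\"older functions on the tower.

\section{Estimates of critical recurrence}

\subsection{The height of a ball}

For a $J$-ball $B$, let $\cS(B)$ be the set of small critical balls that contain $F^t(B)$ for some $0\leq t<T(B)$. It is finite, and it is empty if $B$ is large. For a finite set $\cN$ of critical balls put $w(\cN)=\sum_{C\in\cN}(e(C)-1)$. The \emph{height} of $B$ is
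\[
H(B)=w(\cS(B)).
\]
It records the closest approach of the orbit of $B$ to each critical point, regardless of the number of approaches.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $B\subseteq B'$, then $\cS(B')\subseteq\cS(B)$. If $C\in\cS(B)$, then $\cS(C)\subseteq\cS(B)$ and $T(C)\leq T(B)$.
\item If $B$ is small, then no member of $\cS(F(B))$ is contained in $B$. Moreover, $H(F(B))$ and $H(B^+)$ are at most $H(B)-(e(B)-1)$.
\item For $t\leq T(B)$ we have $\prod_{j<t}e(F^j(B))\leq2^{H(B)-H(F^t(B))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from (P1), since $F$ preserves inclusions. A member $C$ of $\cS(F(B))$ has $T(C)<T(B)$, so $C\not\subseteq B$ by (P1). In particular $B\notin\cS(F(B))$. Each member of $\cS(B^+)$ contains $B^+$ or lies in $\cS(F(B))$, so also $B\notin\cS(B^+)$. Both sets are contained in $\cS(B)$, and $B\in\cS(B)$ if $B$ is critical. This proves the second statement. The third follows because $e\leq2^{e-1}$.
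\end{proof}

\begin{lemma}\label{lip}
For every small ball $B$,
\[
H(B)\leq H(B^+)+E-1.
\]
\end{lemma}

\begin{proof}
Call a set $\cR$ of small critical balls \emph{saturated} if $\cS(C)\subseteq\cR$ for all $C\in\cR$. We prove the following claim by induction on $T(B)$. If $B$ is small, $\cR\supseteq\cS(B^+)$ is saturated and $\cN=\cS(B)\setminus\cR$, then $\cN$ contains a possibly empty family $\mathcal P$ of pairwise disjoint balls such that
\begin{equation}\label{claim}
1+w(\cN)\leq\prod_{C\in\mathcal P}e(C).
\end{equation}
The lemma follows by taking $\cR=\cS(B^+)$, since disjoint critical balls contain different critical points.

Put $e=e(B)$. By (P2) there are balls
\begin{equation}\label{chain}
F(B^+)=D_0\supset D_1\supset\dots\supset D_e=F(B),
\end{equation}
each a child of the preceding one. The sets $\cR_i=\cR\cup\cS(D_i)$ are saturated and increase with $i$. We have $\cS(D_0)\subseteq\cS(B^+)$, where (P2) is used if $B^+$ is large. Hence $\cR_0=\cR$.

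Let $\cN_i=\cS(D_i)\setminus\cR_{i-1}$ for $1\leq i\leq e$. Every small critical ball strictly containing $B$ lies in $\cS(B^+)$, so
\[
\cN\setminus\{B\}=\cN_1\cup\dots\cup\cN_e.
\]
Each $\cN_i$ satisfies (\ref{claim}) with some family $\mathcal P_i$. This is trivial if $D_i$ is large, and otherwise it is the induction hypothesis, because $T(D_i)<T(B)$.

If $e=1$, then $\cN=\cN_1$. If $B\in\cR$, then $\cN$ is empty. In the remaining case $B\in\cN$, and we choose $i$ with $w(\cN_i)$ maximal. The members of $\cN_i$ do not strictly contain $B$, and by Lemma \ref{basic} they are not contained in $B$. They are therefore disjoint from $B$. Since
\[
1+w(\cN)\leq e+e\,w(\cN_i)\leq e\prod_{C\in\mathcal P_i}e(C),
\]
we may take $\mathcal P=\mathcal P_i\cup\{B\}$.
\end{proof}

\subsection{Escape times}

A \emph{state} is a large ball or a small critical ball. Let $\Sigma$ be the set of states. The height of a small critical ball is at least the number of small balls containing it, so only finitely many states have height below any given bound. In particular,
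\[
\Sigma_0=\{C\in\Sigma:H(C)\leq E-1\}
\]
is finite. For a $J$-ball $B$, let $\tau(B)$ be the first $t\geq0$ such that $F^t(B)$ is a state, and denote this state by $\Phi(B)$. Then $f^t:B\to F^t(B)$ is a similarity for all $t\leq\tau(B)$.

\begin{lemma}\label{two}
Let the $J$-ball $B$ be a child of $C$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $\tau(B)<T(C)$, the ball $\Phi(B)$ is small and critical, and $F^t(B)$ is a child of $F^t(C)$ for all $t\leq\tau(B)$.
\item[(ii)] $T(B)\leq T(C)+T_0$ and $\Phi(B)\in\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P2), $F^t(B)$ is a child of $F^t(C)$ for $t\leq\min\{\tau(B),T(C)\}$. If $\tau(B)<T(C)$, this gives (i). Otherwise $F^{T(C)}(B)$ is a child of a large ball. Its escape time is at most $T_0$, and its height is at most $E-1$ by Lemma \ref{lip}. This gives (ii).
\end{proof}

\begin{theorem}\label{time}
Every state $C$ satisfies $T(C)\leq T_0\,3^{H(C)}$. Consequently, $\tau(B)\leq2T_0\,3^{H(C)}$ for every child $B$ of $C$ that meets $J$.
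\end{theorem}

\begin{proof}
We use induction on $H(C)$, and may assume that $C$ is small and critical. Put $e=e(C)$ and $M=T_0\,3^{H(C)-e+1}\geq T_0$. Let $D_0,\dots,D_e$ be the balls (\ref{chain}) for $B=C$.

If $C^+$ is small, then $1+T(D_0)=T(C^+)\leq M$ by Lemma \ref{basic} and the induction hypothesis. If $C^+$ is large, then $1+T(D_0)=1\leq M$. Moreover $H(\Phi(D_i))\leq H(F(C))\leq H(C)-e+1$, so $T(\Phi(D_i))\leq M$. In both cases of Lemma \ref{two} we get $T(D_i)\leq T(D_{i-1})+M$. Hence
\[
T(C)=1+T(D_e)\leq(e+1)M\leq3^{e-1}M.
\]
The last assertion follows from Lemma \ref{two}.
\end{proof}

\section{Invariant measures and ergodicity}

\subsection{A Markov chain of balls}

We define a Markov chain on $\Sigma$. From a state $C$, choose one of its $q$ children $B$ uniformly. If $B$ meets $J$, move to $\Phi(B)$. Otherwise the chain is killed.

This chain is realized by the dynamics. Let $x_0$ be uniformly distributed in a state $C_0$. Given $x_n\in C_n$, let $B$ be the child of $C_n$ containing $x_n$. If it meets $J$, put
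\[
\tau_n=\tau(B),\qquad C_{n+1}=\Phi(B),\qquad x_{n+1}=f^{\tau_n}(x_n).
\]
By induction, $C_0,\dots,C_n$ depend only on the ball about $x_0$ lying $n$ levels below $C_0$. They are defined exactly when this ball meets $J$, and $f^{\tau_0+\dots+\tau_{n-1}}$ is then a similarity from this ball onto $C_n$. So $x_n$ is uniformly distributed in $C_n$ given the past, and $(C_n)$ is the chain just described.

In the next two lemmas $\lambda\geq3$ is a real number, $h(C)=\lambda^{H(C)}$ and $\theta=\lambda^E/q$.

\begin{lemma}\label{drift}
For every initial state $C$, we have
$\mathbb E_C[h(C_1);\,C_1\in\Sigma\setminus\Sigma_0]\leq\theta h(C)$.
\end{lemma}

\begin{proof}
Only children $B$ in case (i) of Lemma \ref{two} contribute. Group them by $t=\tau(B)$, and put $j=H(C)-H(F^t(C))$. The ball $F^t(C)$ is small and critical. By Lemma \ref{basic}, different values of $t$ therefore give different integers $j\geq0$.

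For given $t$, the ball $\Phi(B)$ is the unique critical child of $F^t(C)$. By Lemmas \ref{local} and \ref{basic}, the group has at most $\prod_{i<t}e(F^i(C))\leq2^j$ members. By Lemma \ref{lip}, $H(\Phi(B))\leq H(C)-j+E-1$. So the expectation is at most
\[
\frac1q\sum_{j\geq0}2^j\lambda^{H(C)-j+E-1}=\frac{\lambda^E}{q(\lambda-2)}\,h(C)\leq\theta h(C).\qedhere
\]
\end{proof}

If $\theta<1$, it follows that almost surely the chain is either killed or visits the finite set $\Sigma_0$ infinitely often.

\begin{lemma}\label{decay}
Suppose that $\theta<1$. Let $\Gamma\subseteq\Sigma$ be such that, from every state of $\Gamma$, the chain has positive probability of eventually leaving $\Gamma$ or being killed. Then there are $M>0$ and $\eta<1$ such that
\[
\mathbb E_C[h(C_n);\,C_1,\dots,C_n\in\Gamma]\leq M\eta^nh(C)
\quad\text{for all } C\in\Sigma,\ n\geq0.
\]
\end{lemma}

\begin{proof}
Let $Qu(C)=\mathbb E_C[u(C_1);\,C_1\in\Gamma]$, so that the left-hand side is $Q^nh(C)$. Almost every path that stays in $\Gamma$ forever visits some state of $\Sigma_0\cap\Gamma$ infinitely often. By hypothesis such paths have probability zero. Hence $Q^n1\to0$ pointwise. Since $Q^n1\leq1$ and the sublevel sets of $h$ are finite, $(Q^n1)/h\to0$ uniformly.

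Lemma \ref{drift} gives $Qh\leq\theta h+\lambda^{E-1}$, and thus
\[
Q^nh\leq\theta^nh+\lambda^{E-1}\sum_{j<n}\theta^{n-1-j}Q^j1.
\]
Therefore $\sup(Q^nh/h)\to0$. This sequence is submultiplicative, so it tends to zero exponentially.
\end{proof}

\subsection{Absolutely continuous invariant measures}

\begin{proof}[Proof of Theorem \ref{A}]
Fix any $s>1$ with $q>3^{sE}$, and take $\lambda=3^s$. Then $\theta<1$. For $x\in J$ we start the chain at the ball of depth one containing $x$, which is large.

Let $\Gamma$ be the set of states not contained in $J$. Each of them contains a ball disjoint from $J$, so Lemma \ref{decay} applies. If a ball of depth $n+1$ meets $\partial J$, then the corresponding states $C_0,\dots,C_n$ lie in $\Gamma$. Hence these balls have total measure $O(\eta^n)$, and there are $O((\eta q)^n)$ of them. This proves the first statement.

Call a state \emph{recurrent} if the chain started there returns to it with probability one. For almost every $x\in J$, the chain visits some state of $\Sigma_0$ infinitely often, and that state is recurrent.

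Let $C\in\Sigma_0$ be recurrent, and let $\rho$ be the number of steps until the first return to $C$. The first returns partition $C$, up to a null set, into proper subballs $B_i$. On $B_i$ the function $r=\tau_0+\dots+\tau_{\rho-1}$ has a constant value $r_i$, and $f^{r_i}$ maps $B_i$ onto $C$ through similarities. Apply Lemma \ref{decay} to the set of states other than $C$ that can be reached from $C$. Together with Theorem \ref{time} and Minkowski's inequality, it gives
\[
\mathbb E_C[r^s]^{1/s}\leq2T_0\sum_{n\geq0}\mathbb E_C\big[3^{sH(C_n)};\,\rho>n\big]^{1/s}<\infty.
\]

Proposition \ref{young} now provides an ergodic, absolutely continuous invariant probability measure $\nu_C$. It is carried by $J$, because the chain started at $C$ is almost surely never killed. It dominates a multiple of $m|_C$, so almost every point of $C$ is generic for it. Almost every point of $J$ is mapped into one of these finitely many balls $C$ by one of countably many similarities. This proves the second statement.

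For the third, put $\ell=\gcd(r_i)$ and apply Proposition \ref{young} to $f^\ell$ with return times $r_i/\ell$. By (\ref{nu}), the resulting measure $\nu'$ satisfies $\nu_C=\frac1\ell\sum_{j<\ell}f^j_*\nu'$.
\end{proof}

\subsection{The number of ergodic components}

In this subsection $q$ is arbitrary. A \emph{projective ball} is a set $D=\sigma(\cO)$ with $\sigma\in\mathrm{PGL}_2(K)$. We write $\hat D$ for the image under $\sigma$ of the closed unit disc of $\Cp$. Then $\hat D\cap X=D$, and disjoint projective balls have disjoint discs.

\begin{lemma}\label{wronski}
Suppose that $p>d$ and that $\hat D$ contains no critical point of $f$. Then $f(D)$ is a projective ball and $f(\hat D)=\widehat{f(D)}$.
\end{lemma}

\begin{proof}
We may assume that $D=\cO$. The numerator and denominator of $f$ span a plane in $K[x]$. This plane has a basis $P_1,P_2\in\cO[x]$ whose reductions are non-zero, of degrees $a>b$. Since $0<a-b<p$, the reduction of $P_1'P_2-P_1P_2'$ has degree $a+b-1$. The polynomial $P_1'P_2-P_1P_2'$ has no zero in $\hat D$, so $a=1$ and $b=0$. Thus $P_1/P_2$ maps both $D$ and $\hat D$ bijectively onto themselves. Finally, $f=\sigma\circ(P_1/P_2)$ for some $\sigma\in\mathrm{PGL}_2(K)$.
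\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $A_1,\dots,A_N\subseteq J$ be disjoint Borel sets of positive measure that are completely invariant in $X$. It suffices to bound $N$, and we may assume that $N\geq2$. Write $\delta_i(B)=m(A_i\cap B)/m(B)$. This density is preserved when an iterate of $f$ maps $B$ by a similarity.

Since $f$ is Lipschitz on $\PP(\Cp)$, only finitely many $J$-balls have $T\leq k$, for any given $k$. For a critical point $c\in J$, let $V_k(c)$ be the largest ball about $c$ with $T>k$. These balls shrink to $c$ as $k\to\infty$.

Let $(C_n)$ be the path of a density point of $A_i$, so that $\delta_i(C_n)\to1$. There are two cases.
\begin{enumerate}
\item[(a)] Some state occurs infinitely often. Then $\delta_i=1$ on this state.
\item[(b)] We have $T(C_n)\to\infty$. Choose $n_1$ such that $C_n\notin\Sigma_0$ and $\delta_i(C_n)>1/2$ for $n\geq n_1$. Given $k\geq T(C_{n_1})$, take the first $n\geq n_1$ with $T(C_{n+1})>k$. By Lemma \ref{two}, $T(C_{n+1}^+)\leq T(C_n)\leq k$. Hence $C_{n+1}=V_k(c)$ for some $c$.
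\end{enumerate}
Thus, for every large $k$, each $A_i$ has density greater than $1/2$ in a large ball or in one of the balls $V_k(c)$. No ball serves two indices $i$, so $N$ is bounded.

Now let $p>d$. In case (a), we claim that $A_i$ has full measure in a projective ball $D_i$ such that $\hat D_i$ contains a critical point. Otherwise, take a ball $D$ in which $A_i$ has full measure. By Lemma \ref{wronski} and induction, each $f^n(\hat D)$ is the disc of a projective ball in which $A_i$ has full measure. These discs omit all density points of $X\setminus A_i$. This contradicts Montel's theorem, since $D$ meets $J$.

Assign to each $i$ in case (a) a critical point in $\hat D_i$. These points are distinct, because the balls $D_i$ are disjoint. Take $k$ so large that, in addition, $V_k(c)\subseteq D_i$ whenever $c\in D_i$. Assign to each $j$ in case (b) a critical point $c$ with $\delta_j(V_k(c))>1/2$. These points are distinct and lie in no $\hat D_i$. Hence $N\leq2d-2$.
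\end{proof}

\subsection{The Fatou set over $\Qp$}

The description of the Fatou set needed for Theorem \ref{B} is essentially known \cite{Ben,RL,FL,FLNW1}. We include a short proof.

\begin{proof}[Proof of Theorem \ref{B}]
We have $p>d$ and $p>3^E$. By Theorem \ref{A}, almost every point of $J$ is generic for one of finitely many measures. Their sets of generic points in $J$ are disjoint, completely invariant and of positive measure. By Theorem \ref{E} there are at most $2d-2$ of them.

The preperiodic points are countable, so let $x\notin J$ be a point with infinite orbit. Let $Y$ be the union of the finitely many balls that are disjoint from $J$ and either have depth one or have a large parent. Let $B$ be the largest ball about $x$ disjoint from $J$. If $x\notin Y$, then $B^+$ is small. By Lemma \ref{local}, $f^t(B)$ is then a child of $F^t(B^+)$ for all $t\leq T(B^+)$. So the orbit of $x$ enters $Y$, and by repetition it does so infinitely often. It therefore accumulates at a point $y\notin J$.

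Choose a ball $U\ni y$ such that all the discs $f^n(\hat U)$ have radius less than one. Among those that contain $\hat U$, let $\hat U'$ be the largest. The orbit of $x$ returns to $U$, so $f^\ell(\hat U')$ meets $\hat U'$ for some $\ell\geq1$. By maximality, $f^\ell(\hat U')\subseteq\hat U'$.

After replacing $\ell$ by a multiple, the orbit of $x$ enters a child of $U'$ that is invariant under $f^\ell$. Identify this child with $\Zp$. There $f^\ell$ is a convergent power series over $\Zp$ whose reduction has the form $a+bz$. If $b=0$, it is a contraction, and the first alternative holds.

Otherwise some iterate $g$ is congruent to the identity modulo $p$. Let $z\in\Zp$ be a point of the orbit of $x$. Since $p\geq3$, the map $n\mapsto g^n(z)$ is given by a power series converging on $\Zp$ \cite[Theorem 1]{Poonen}. It is not constant, so the closure $Z$ of the $g$-orbit of $z$ has interior points. As $g$ is an isometry, it is minimal and uniquely ergodic on $Z$, and hence $Z$ is open. The derivative of $g$ does not vanish, so the finitely many sets $f^j(Z)$ are also open. Their union gives the second alternative.
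\end{proof}

\section{The polynomial case}

\begin{proof}[Proof of Theorem \ref{C}]
Here $E\leq2^{d-1}$. By Theorem \ref{A}, it suffices to prove that $J$ has empty interior. For this we apply Lemma \ref{lip} at all scales.

Let $L$ be the splitting field of $f'$ over $K$. In this proof, balls are ordinary closed balls of $L$, and $F$ is again defined by $f(\hat B)=\widehat{F(B)}$. Let $e(B)-1$ be the number of critical points in $B$, counted with multiplicity. Since $p>d$, the integer $e(B)$ is the degree of $f$ on $\hat B$. It is also the degree on the concentric open disc with the radius of $B^+$, which contains the same critical points. Hence $F(B)$ lies $e(B)$ levels below $F(B^+)$.

Choose a ball $D$ with $F(D)\supseteq D$, so big that $J$ lies in a single child of $D$. Call a $J$-ball large if it contains $D$. Then (P1) and (P2) hold. The proofs of Lemma \ref{basic} and of (\ref{claim}) use only these properties and the fact that $F$ preserves inclusions. They give $H(B)\leq H(B^+)+2^{d-1}-1$.

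We identify each ball of $K$ with the ball of $L$ having the same center and radius. Since $[L:K]\leq(d-1)!$, passing from a ball of $K$ to one of its $q$ children in $K$ increases $H$ by at most $\kappa=(d-1)!\,2^{d-1}$. Note that $q>3^\kappa\geq d\,2^\kappa$.

Suppose that $J$ contains a ball $B$ of $K$, and choose it with $H(B)$ minimal. For $t\leq T(B)$, the map $f^t:\hat B\to f^t(\hat B)$ reduces to a polynomial over $\mathbb F_q$ of degree $N_t=\prod_{j<t}e(F^j(B))$, which is prime to $p$. For $t=T(B)$, this polynomial takes a single value on $\mathbb F_q$, by the choice of $D$. So $N_{T(B)}\geq q$.

Let $t$ be the first time with $N_t>2^\kappa$. Then $N_t\leq d\,2^\kappa<q$, so the derivative of the reduced polynomial is non-zero at some point of $\mathbb F_q$. The corresponding child of $B$ in $K$ is mapped by $f^t$ onto a child $B'$ of $F^t(B)$ in $K$. Thus $B'\subseteq J$, and Lemma \ref{basic} gives
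\[
H(B')\leq H(F^t(B))+\kappa\leq H(B)-\log_2N_t+\kappa<H(B).
\]
This contradicts the choice of $B$.
\end{proof}

\section{The Fibonacci case}

In this section we prove Theorem \ref{D}. The combinatorics is that of the Fibonacci maps of real and complex dynamics; see \cite{LM}. Balls are now ordinary balls in $\Zp$, and \emph{class $i$} means $i+p\Zp$.

\subsection{The family}

Let $I=\{-1,0,\dots,k\}$. For $i\in I$ put $y_i=(x-i)/p$ and $b_i=p^3/(x-i)^4$. Given a parameter $v\in\Zp$, let
\[
g_{-1}=y_{-1},\qquad g_0=v+y_0^2,\qquad g_i=i-1+y_i^2\quad(1\leq i\leq k),
\]
and define
\[
f_v(x)=\frac{x+1+\sum_{i\in I}b_ig_i}{1+\sum_{i\in I}b_i}.
\]
This map has degree at most $4k+9$. On class $i\in I$, multiplying the numerator and denominator by $py_i^4$ shows that
\[
f_v=g_i+py_i^4u_i(y_i),
\]
where $u_i$ is a convergent power series over $\Zp$. Every other class $i$ is mapped isometrically onto class $i+1$, and so eventually onto class $-1$. The latter is mapped by a similarity onto $\Zp$.

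The critical points in $\Zp$ are thus $0,\dots,k$. They are simple, $f_v(0)=v$, and $f_v(i)=i-1$ for $1\leq i\leq k$. The disc $|x|>1$ is invariant, so $J\subseteq\Zp$. Finally,
\begin{equation}\label{param}
|f_v(x)-f_{v'}(x)|\leq|v-v'|\quad\text{for all }x\in\Zp.
\end{equation}

\subsection{The choice of parameter}

Let $s_0=s_1=1$ and $s_{a+1}=s_a+s_{a-1}$, and put $Z_a=p^a\Zp$.

\begin{lemma}\label{fib}
There is $v\in\Zp$ such that $f=f_v$ has the following properties for all $a\geq1$.
\begin{enumerate}
\item $f^{s_a-1}$ maps $P_a=v+p^{2a-2}\Zp$ onto $Z_{a-1}$. The balls $f^j(P_a)$, $0\leq j<s_a-1$, are non-critical and lie in the classes $0$ and $-1$.
\item Exactly two children $\pm W_a$ of $Z_a$ are mapped by $f^{s_a}$ into $Z_a$. They do not contain $0$, and they are mapped onto $Z_a$ by similarities.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P\xrightarrow{n}D$ if the following holds for every parameter $v$ in the ball $P$. The balls $f_v^j(P)$, $0\leq j<n$, are non-critical and lie in the classes $0$ and $-1$; the balls $f_v^j(P)$, $1\leq j\leq n$, have larger radius than $P$; and $f_v^n(P)=D$. In this situation (\ref{param}) shows that the first $n$ images of each child of $P$ do not depend on $v\in P$. Hence each child $D'$ of $D$ determines a child $P'$ of $P$ with $P'\xrightarrow{n}D'$. This correspondence is an affine bijection of $\mathbb F_p$.

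We construct balls $P_1\supset P_1'\supset P_2\supset P_2'\supset\cdots$, each a child of the preceding one, such that
\[
P_a\xrightarrow{s_a-1}Z_{a-1},\qquad P_a'\xrightarrow{s_{a+1}-1}Z_{a-1},
\]
and such that the second statement holds for $a$ and all $v\in P_a'$, with $W_a$ independent of $v$. Their common point is the required parameter.

Start with $P_1=\Zp$, $P_1'=-1+p\Zp$ and $W_1=p+p^2\Zp$. Let $a\geq2$, and let $P_a$ be the child of $P'_{a-1}$ with $P_a\xrightarrow{s_a-1}Z_{a-1}$. For $v\in P_a$, the map $f_v^{s_a}:Z_a\to Z_{a-1}$ acts on children as
\[
\xi\mapsto\beta+\alpha\xi^2.
\]
Here $\alpha\in\mathbb F_p^*$ does not depend on $v$, and $\beta$ can be prescribed by choosing the child $P_a'$ of $P_a$ that contains $v$. Since $-1$ is not a square modulo $p$, we can let $\beta$ represent one of the two balls $\pm W_{a-1}$ in such a way that $-\beta/\alpha$ is a square. Its two square roots define $\pm W_a$.

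Now $P_a'$ reaches $W_{a-1}$ or $-W_{a-1}$ after $s_a-1$ steps. Its next image is a child of $P_{a-1}$, which has larger radius than $P_a'$. After $s_{a-1}-1$ further steps, this child is mapped onto $Z_{a-1}$. Hence $P_a'\xrightarrow{s_{a+1}-1}Z_{a-1}$, which completes the induction.
\end{proof}

\subsection{Non-existence of an invariant density}

\begin{proof}[Proof of Theorem \ref{D}]
Let $f$ be given by Lemma \ref{fib}. Since $f^{s_a}(\hat Z_a)=\hat Z_{a-1}$, the critical point $0$ is recurrent and lies in $J$. Its orbit stays in the classes $0$ and $-1$.

We say that a ball \emph{leads to} another if some iterate of $f$ is a similarity from the first onto the second. A \emph{piece} is a maximal non-critical ball. A non-critical class leads to $\Zp$. A piece in class $i$, $1\leq i\leq k$, leads to a class or to a piece in class $i-1$. A piece in class $0$ is a child of some $Z_a$, $a\geq 1$, and leads to a child of $Z_{a-1}$. By induction it leads to one of $Z_1,\dots,Z_a$ or to a non-zero class.

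So every piece leads to a critical ball, where $\Zp$ counts as critical. A ball lying $n\geq1$ levels below a piece therefore leads to a critical ball, or to a ball at most $n-1$ levels below a piece. By induction, every ball leads to a critical ball, and hence contains an iterated preimage of $0$. Thus $J=\Zp$ and $E=2^{k+1}$.

Assume now that $p<\phi^{2^k}$, so that $k\geq1$. Let $U$ be class $k$, and let $A$ be the set of points of $\Zp$ whose orbit never meets $U$. We first show that $A$ is null. Let $\delta(B)$ be the density of $A$ in $B$. If $B$ leads to $B'$, then $\delta(B)\leq\delta(B')$.

The image of a critical class contains $(p-1)/2>k+1$ classes, and so contains a non-critical one. Hence every class contains a ball leading to $U$, and the maximum $\mu$ of $\delta$ over the non-zero classes is less than one. Put $\delta_a=\delta(Z_a)$ and $\mu_a=\max\{\mu,\delta_1,\dots,\delta_{a-1}\}$. Averaging over the children of $Z_a$ gives
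\[
p\,\delta_a\leq\delta_{a+1}+2\delta_a+(p-3)\mu_a\qquad(a\geq1).
\]
If $\delta_a>\mu_a$ for some $a$, then $\delta_{a+1}-\mu_{a+1}\geq(p-3)(\delta_a-\mu_a)$. Repeating this would make the densities unbounded, since $p\geq7$. So $\delta_a\leq\mu$ for all $a\geq 1$. It follows that $\delta\leq\mu$ on all pieces, hence on all critical balls, and hence on all balls. By the density theorem, $A$ is null.

Next, $f$ maps each piece by a similarity onto $\Zp$, onto a class, or onto a maximal ball omitting a critical value. The ball $U$ is disjoint from the forward orbits of the critical values $k-1,\dots,0,v$. So $f^{-n}(U)$ is a union of balls mapped onto $U$ through similarities, for every $n$. Consequently the first return map to $U$ is defined almost everywhere, and its branches are similarities onto $U$. It therefore preserves $m|_U$ and is ergodic, being a Bernoulli shift.

Suppose that $\nu$ is an absolutely continuous invariant probability measure on $\Zp$. Since $A$ is null, $\nu(U)>0$. The measure $\nu|_U$ is invariant under the first return map, so it is a positive multiple of $m|_U$. The map $f^k$ sends $k+p^{n+2}\Zp$ into $Z_a$, where $a=2^kn+2$. Hence there is $\gamma>0$ such that
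\[
\nu(Z_a)\geq \gamma\,p^{-n}\quad\text{for all }n\geq0.
\]

On the other hand, no point of $Z_a$ returns to $Z_a$ at a time $j$ with $0<j<s_a$. Indeed, the disc $f^j(\hat Z_a)$ omits $0$, so it could meet $\hat Z_a$ only by being contained in it. This would give $0\in f^{s_a}(\hat Z_a)\subseteq f^{s_a-j}(\hat Z_a)$, which is false. The sets $f^{-j}(Z_a)$, $0\leq j<s_a$, are therefore disjoint, and
\[
\nu(Z_a)\leq1/s_a\leq\phi^{-2^kn}.
\]
For large $n$ the two estimates contradict $p<\phi^{2^k}$.
\end{proof}

\end{document}
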